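\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\pa{\partial}
\def\na{\nabla}
\def\eps{\varepsilon}
\def\div{\mathrm{div}\,}
\def\tr{\mathrm{tr}\,}
\def\L{\mathcal L}
\def\E{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{Ideal flow past the onset of cavitation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler equations in $\RR^n$, $n\ge3$, for a liquid which can be neither compressed nor put under tension: $\rho\le1$, $p\ge0$ and $p(1-\rho)=0$. A classical incompressible flow solves this system until its pressure reaches zero. We prove that, if this happens in a nondegenerate way, the motion continues for a positive time and is unique among weak solutions satisfying the energy inequality. At a nondegenerate pressure minimum a cavitated zone is born, asymptotic to an explicit ellipsoid of size $\sqrt t$. The construction rests on the principle, taken from the work of Guillen, Kim and Mellet on Hele-Shaw flows, that the pressure solves an obstacle problem at every time.
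\end{abstract}

\maketitle

\section{Introduction}

An ideal liquid which fills $\RR^n$, $n\ge3$, under an ambient pressure $\bar p>0$ is usually described by Euler's equations
\begin{equation}\label{euler}
\pa_tu+u\cdot\na u+\na P=0,\qquad \div u=0,\qquad P\to\bar p\ \text{ as }|x|\to\infty .
\end{equation}
The pressure solves $-\Delta P=\lambda$, where $\lambda=\tr((\na u)^2)$. It is superharmonic if the flow is irrotational \cite{Bo}. In the core of a vortex, however, $\lambda$ is negative, and nothing prevents $P$ from changing sign. A liquid which sustains no tension then cavitates, and \eqref{euler} ceases to describe it. This difficulty was already pointed out by Hadamard \cite{Ha}.

\medskip

We consider the model in which incompressibility is replaced by a one-sided constraint:
\begin{equation}\label{CE}
\begin{cases}
\pa_t\rho+\div(\rho u)=0,\\
\pa_t(\rho u)+\div(\rho u\otimes u)+\na p=0,\\
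0\le\rho\le1,\qquad p\ge0,\qquad p(1-\rho)=0 .
\end{cases}
\end{equation}
These are the \emph{constrained Euler equations}, which also arise for two-phase flows \cite{BBCR} and for congested crowds \cite{DHN,MP}. As long as $P\ge0$, a solution of \eqref{euler} solves \eqref{CE} with $\rho=1$. Our question is what happens afterwards. Moreau \cite{Mo1,Mo2} showed in the 1960s that Gauss's principle of least constraint determines the \emph{acceleration} of a cavitating liquid at one instant, through a unilateral variational problem. This does not say whether a motion with that acceleration exists, or whether it is the only one.

\medskip

Most of the theory of \eqref{CE} is one-dimensional. Weak solutions are built from sticky blocks in \cite{Be1} and from solid particles in \cite{Pe}, and the approximation by stiff pressure laws is justified for smooth solutions in \cite{BP}. Berthelin \cite{Be2} extended the block construction to several dimensions by splitting along the coordinate directions, which gives neither uniqueness nor a description of the interface. With viscosity, global weak solutions are known in several dimensions \cite{LM}. The well-posedness theory of the free boundary Euler equations (see \cite{IPTT} and its references) concerns a material surface which is present from the start and on which $\na p\ne0$. Here the interface is created by the flow, is crossed by the particles, and $\na p$ vanishes on it. To our knowledge, no existence and uniqueness theorem covering this change of phase was available in more than one dimension.

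\medskip

We prove such a theorem. The starting point is an idea of Guillen, Kim and Mellet \cite{GKM}. For a Hele-Shaw flow with a source of variable sign, they showed that the pressure solves an obstacle problem at \emph{every} time, and that the density starts to decrease where the solution of this problem vanishes. We use this as an equation of motion, with the source $\lambda$ now generated by the flow. Writing $D_t=\pa_t+u\cdot\na$, we solve
\begin{equation}\label{OE}
D_tu=-\na p,\qquad p\ge0,\qquad -\Delta p\ge\lambda,\qquad p\,(\Delta p+\lambda)=0 .
\end{equation}
Taking the divergence of the first equation gives
\begin{equation}\label{div}
D_t\,\div u=-\lambda\chi_{\{p=0\}}\ge0 .
\end{equation}
The density transported by $u$ thus stays below $1$, and \eqref{OE} produces a solution of \eqref{CE} provided that no particle returns from $\{p=0\}$ to $\{p>0\}$.

\medskip

There are two difficulties. The first is to prove that no particle returns, although the free boundary is singular at the onset and starts with infinite speed. The second is that $D^2p$ jumps across the free boundary, so that $\na p$ does not belong to the spaces in which Euler's equations are well posed. Both are resolved by one barrier, which compares $D_tp$ with a multiple of $p$. It shows that the cavity only gains particles. It also shows that each particle crosses the interface fast enough for the time integral of \eqref{div} to be more regular than its right hand side. No regularity theory for the free boundary is needed. The comparison is modeled on Caffarelli's directional monotonicity argument \cite{Ca}. The regularity of the crossing time is also central in the work \cite{CJK} on tumor growth.

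\medskip

Our results are local in time and concern cavities which grow. We do not treat the collapse of a cavity, where we expect the velocity to become discontinuous, nor the case $n=2$.

\medskip

The paper is arranged as follows. Section 2 contains the statements, and the solution is constructed in Section 3. Section 4 deals with arbitrary weak solutions: it identifies their initial pressure and proves uniqueness. Section 5 describes the birth of the cavity. Appendix A shows that our hypotheses are satisfied by actual flows.

\section{Notations and main results}

\subsection{Assumptions}
We fix $n\ge3$, $\bar p>0$ and $2n<s<\infty$. Velocities are taken in
\[
Y=H^2(\RR^n;\RR^n)\cap W^{2,s}(\RR^n;\RR^n)\subset C^{1,\alpha},\qquad \alpha=1-n/s,
\]
and $X_t$ denotes the flow of a velocity field. We set $2^*=2n/(n-2)$ and $\dot H^1=\{\varphi\in L^{2^*};\ \na\varphi\in L^2\}$, and we let $G$ be the fundamental solution of $-\Delta$. For $u\in Y$ we define
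\[
\lambda[u]=\tr((\na u)^2),\qquad P[u]=\bar p+G*\lambda[u],
\]
and we denote by $p[u]$ the unique solution of the obstacle problem
\begin{equation}\label{obstacle}
\min_{\varphi\in E}\int_{\RR^n}\frac12|\na\varphi|^2-\lambda[u]\,(\varphi-\bar p)\,dx,\qquad E=\{\varphi\ge0;\ \varphi-\bar p\in\dot H^1\}.
\end{equation}
By Lemma \ref{lem:pen} below, $p[u]$ is $C^{1,1}$ and its zero set is compact. It coincides with $P[u]$ when $P[u]\ge0$.

\begin{assumption}\label{ass:data}
We have $u_0\in Y$, $\div u_0\ge0$ and $0\le\rho_0\le1$. With $p_0=p[u_0]$ and $Z=\{p_0=0\}$, we have $\rho_0=1$ and $\div u_0=0$ outside $Z$.
\end{assumption}

This holds for all incompressible data in $Y$, that is when $\rho_0=1$ and $\div u_0=0$. The next assumption says that the cavity is about to grow. We set
\begin{equation}\label{S}
S[u,p]=-2\tr((\na u)^3)-4\na u:D^2p-\Delta u\cdot\na p ,
\end{equation}
which is the source in the equation for $D_tp$, and we let $\mathcal H$ be the space of functions of $\dot H^1$ which vanish a.e. in the interior of $Z$.

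\begin{assumption}\label{ass:grow}
\begin{itemize}
\item[(i)] $\lambda[u_0]<0$ on $Z$.
\item[(ii)] $C_c^\infty(\RR^n\setminus Z)$ is dense in $\mathcal H$.
\item[(iii)] The solution $q_0\in\mathcal H$ of $-\Delta q_0=S[u_0,p_0]$ in $\RR^n\setminus Z$ satisfies $q_0(x)/p_0(x)\to-\infty$ as $\mathrm{dist}(x,Z)\to0$, $x\notin Z$.
\end{itemize}
\end{assumption}

Conditions (ii) and (iii) hold in two basic situations. In the first, $Z$ has zero Newtonian capacity and the continuous function $q_0=G*S[u_0,p_0]$ is negative on $Z$. In the second, $Z$ is the closure of an open set with $C^{1,\alpha}$ boundary, and the derivative of $q_0$ along the normal pointing out of $Z$ is negative; note that $p_0\le C\,\mathrm{dist}(\cdot,Z)^2$.

\subsection{Weak solutions and their pressure}

\begin{definition}
A triple $(\varrho,v,\pi)$ is a \emph{weak solution} on $[0,T]$ with data $(\rho_0,u_0)$ if
\[
1-\varrho,\ \varrho|v|^2\in L^\infty(0,T;L^1),\qquad \pi-\bar p\in L^1(0,T;L^1+L^{2^*}),
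\]
if it satisfies \eqref{CE} and the initial conditions in the sense of distributions, and if for a.e. $t$
\begin{equation}\label{energy}
\int\frac12\varrho|v|^2+\bar p\,(1-\varrho)\,dx\le\int\frac12\rho_0|u_0|^2+\bar p\,(1-\rho_0)\,dx .
\end{equation}
\end{definition}

The second term of the energy is the work done against the ambient pressure. Our first result shows that Moreau's principle need not be postulated, since every weak solution obeys it. It is the counterpart with inertia of the characterization of the pressure in \cite{GKM}, and does not require Assumption \ref{ass:grow}.

\begin{theorem}\label{thm:pressure}
Let $\rho_0=1$ and let $u_0\in Y$ be divergence free. Set $A=-u_0\cdot\na u_0-\na p_0$. Then every weak solution satisfies
\[
\frac1\delta\int_0^\delta\pi\,dt\to p_0\ \text{ in }\mathcal D'(\RR^n)\quad\text{as }\delta\to0,
\]
and $\|\sqrt{\varrho}\,(v-u_0-tA)(t)\|_{L^2}=o(t)$ as $t\to0$ outside a null set.
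\end{theorem}

\subsection{Existence and uniqueness}
The following is our main result.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{ass:data} and \ref{ass:grow}, there exist $T>0$ and a weak solution $(\rho,u,p)$ on $[0,T]$, with equality in \eqref{energy}, such that:
\begin{itemize}
\item[(a)] $u\in L^\infty(0,T;Y)\cap C^1(\RR^n\times[0,T])$, $p$ is Lipschitz in $(x,t)$, and $D_tu=-\na p$.
\item[(b)] For every $t\in[0,T]$ we have $p(t)=p[u(t)]$, and the cavity $\{p(t)=0\}$ lies in a fixed ball.
\item[(c)] $\div u\ge0$, $\ p\,\div u=0$, and $D_tp\le Cp$ a.e.
\end{itemize}
\end{theorem}

By (c), a particle which enters the cavity stays there, and by (a) it then travels at constant velocity. Since $p(1-\rho)=0$, the pressure also minimizes \eqref{obstacle} in the smaller class $\{\varphi\in E;\ \varphi(1-\rho(t))=0\}$, which is the analogue of the class used in \cite{GKM}.

\begin{theorem}\label{thm:unique}
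Let $(\rho,u,p)$ be a weak solution with properties \emph{(a)--(c)}. Then every weak solution with the same data satisfies $\varrho=\rho$, $\varrho v=\rho u$ and $\pi=p$ on their common time interval.
\end{theorem}

\subsection{The birth of a cavity}
We now return to our initial question, and place the origin of time at the onset. Equation \eqref{euler} is locally well posed in $Y$ \cite{KP}.

\begin{corollary}\label{cor:onset}
Let $u\in C([-t_0,0];Y)$ solve \eqref{euler}, with $P>0$ for $t<0$. Assume that $Z=\{P(\cdot,0)=0\}$ is nonempty and has zero capacity, and that
\begin{equation}\label{nondeg}
\Delta P>0,\qquad \pa_tP<0\qquad\text{on }Z\times\{0\}.
\end{equation}
Then $(1,u,P)$ extends to a weak solution on $[-t_0,T]$, for some $T>0$, with properties \emph{(a)--(c)}. It is the only weak solution with data $(1,u(-t_0))$.
\end{corollary}

The inequalities \eqref{nondeg} always hold in the non-strict sense. The set $Z$ may be finite or, for instance, a smooth curve such as the core of a vortex ring. At a single nondegenerate minimum the asymptotics are explicit.

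\begin{theorem}\label{thm:shape}
In Corollary \ref{cor:onset}, assume that $Z=\{0\}$ and that $H=D^2P(0,0)$ is positive definite. Set $b=-\pa_tP(0,0)$, and let $\E$ be the ellipsoid centered at $0$ such that
\begin{equation}\label{ellipsoid}
(\tr H)\,G*\chi_\E(y)=b-\tfrac12\,y\cdot Hy\qquad\text{for }y\in\E .
\end{equation}
Then for every $\eta\in(0,1)$ and all sufficiently small $t>0$,
\[
(1-\eta)\sqrt t\,\E\subset\{p(t)=0\}\subset(1+\eta)\sqrt t\,\E .
\]
Moreover $\|1-\rho(t)\|_\infty=O(t^2)$, and the void volume satisfies
\[
\int(1-\rho(t))\,dx\sim\frac{4\,|\E|\,\tr H}{(n+2)(n+4)}\;t^{\,2+n/2}\qquad\text{as }t\to0^+ .
\]
\end{theorem}

In three dimensions the void volume therefore grows like $t^{7/2}$. The cavity is a zone of slightly rarefied liquid: by uniqueness, no weak solution opens an empty bubble instead.

\begin{proposition}\label{prop:example}
For every $n\ge3$ there are divergence free Schwartz fields $u_0$, and values of $\bar p$, for which the solution of \eqref{euler} with $u(0)=u_0$ satisfies the hypotheses of Theorem \ref{thm:shape}. This property persists under divergence free perturbations of $u_0$ which are small in $Y$, after a translation and an adjustment of $\bar p$.
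\end{proposition}

\section{Proof of Theorem \ref{thm:main}}

We penalize the obstacle problem and bound the resulting flows in $Y$, uniformly in the penalization.

Let $V\ge0$ be bounded with compact support, and let $F\in L^{2n/(n+2)}$. The solution in $\dot H^1$ of $(-\Delta+V)\varphi=F$ is $G_VF$, where the operator $G_V$ has a symmetric kernel satisfying
\begin{equation}\label{green}
0\le G_V(x,y)\le G(x-y),\qquad \int V(x)\,G_V(x,y)\,dx\le1 .
\end{equation}
Both facts follow from the maximum principle. For the second one, apply it to $1-G_VV$, which solves the homogeneous equation and tends to $1$ at infinity.

\subsection{The penalized pressure}
Let $u\in Y$, $\lambda=\lambda[u]$ and $P=P[u]$. Then $\lambda\in L^1\cap C^\alpha$ and $\na\lambda\in L^1\cap L^s$. Hence $P$ is bounded in $C^{2,\alpha}$ and tends to $\bar p$ at infinity. For $0<\eps\le1$ we define $p_\eps[u]=P+\phi$, where $\phi$ minimizes
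\[
\int\frac12|\na\phi|^2+\frac1{2\eps}(P+\phi)_-^2\,dx
\]
in $\dot H^1$. Replacing $\phi$ by $\phi_+$ shows that $\phi\ge0$. Thus $p=p_\eps[u]$ is a $C^2$ function, and
\begin{equation}\label{pen}
-\Delta p=\lambda+\beta,\qquad \beta:=p_-/\eps,\qquad p=P+G*\beta .
\end{equation}

\begin{lemma}\label{lem:pen}
Let $\|u\|_Y,\|\tilde u\|_Y\le M$, $p=p_\eps[u]$ and $\tilde p=p_{\tilde\eps}[\tilde u]$. With $C$ depending on $M$ but not on $\eps,\tilde\eps$:
\begin{itemize}
\item[(a)] $0\le\beta\le\|\lambda\|_\infty$, and $\{p\le0\}$ is contained in the compact set $\{P\le0\}$, whose measure is at most $C$.
\item[(b)] $\|p\|_{C^{1,1}}+\|\na p\|_{H^1}\le C$.
\item[(c)] $\|\na(p-\tilde p)\|_2\le C\|u-\tilde u\|_{H^1}+C\sqrt{\eps+\tilde\eps}$. If $\tilde\eps=\eps$, the last term can be dropped, and $|p-\tilde p|\le G*|\lambda-\tilde\lambda|$.
\end{itemize}
As $\eps\to0$, $p_\eps[u]$ converges uniformly to $p[u]$. The limit satisfies $p=P+G*\beta$ and \emph{(a)--(c)}, with $\eps=0$ and $\beta=-\lambda\chi_{\{p=0\}}$.
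\end{lemma}

\begin{proof}
At a negative minimum of $p$ we have $\lambda+\beta\le0$, which bounds $\beta$. The rest of (a) follows from $p\ge P$ and $\|P-\bar p\|_{2^*}\le C$.

By (a), $\lambda+\beta$ is bounded in $L^1\cap L^\infty$. This gives (b), except for the bound on $\|D^2p\|_\infty$, for which we use the classical argument of \cite{BK}. Let $L=\|D^2P\|_\infty$ and $\delta^2\phi(x)=\phi(x+e)+\phi(x-e)-2\phi(x)$, with $e\ne0$. On the bounded open set where $\delta^2\phi<-L|e|^2$ we have $\delta^2p<0$. Since $r\mapsto r_-$ is convex and nonincreasing, it follows that $-\Delta\delta^2\phi=\delta^2\beta\ge0$ there. By the minimum principle this set is empty. So $D^2\phi\ge-L\,\mathrm{Id}$, and $\Delta\phi\le0$ gives $|D^2\phi|\le CL$.

For (c), we test the difference of the two equations with $p-\tilde p$. We have $(\beta-\tilde\beta)(p-\tilde p)\le(\eps+\tilde\eps)\beta\tilde\beta$ and $\|\lambda-\tilde\lambda\|_{L^1\cap L^2}\le C\|u-\tilde u\|_{H^1}$, whence the first estimate. If $\tilde\eps=\eps$, then $\beta-\tilde\beta=-W(p-\tilde p)$ for a compactly supported $W$ with $0\le W\le1/\eps$. So $p-\tilde p=G_W(\lambda-\tilde\lambda)$, which gives the other claims.

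By (b) and (c), $p_\eps[u]$ converges uniformly to a $C^{1,1}$ function $p$ such that
\begin{equation}\label{char}
p\in E,\qquad -\Delta p=\lambda+\beta,\qquad 0\le\beta\in L^1\cap L^\infty,\qquad \beta p=0 .
\end{equation}
These conditions give $\int\na p\cdot\na(\varphi-p)-\lambda(\varphi-p)=\int\beta\varphi\ge0$ for all $\varphi\in E$, so they characterize $p[u]$. Finally $D^2p=0$ a.e. in $\{p=0\}$, which identifies $\beta$.
\end{proof}

We also record the usual nondegeneracy property. Suppose that $\lambda\le-c<0$ in $\overline B_r(x)$, and that $p(x)\ge0$ if $\eps>0$, or $p(x)>0$ if $\eps=0$. Then
\begin{equation}\label{growth}
\max_{\overline B_r(x)}p\ge\frac{cr^2}{4n}.
\end{equation}
Indeed, at a maximum point $y$ of $p(y)-\frac c{4n}|y-x|^2$ in $\overline B_r(x)$ we have $p(y)\ge p(x)$. Hence $\Delta p(y)=-\lambda(y)\ge c$, and $y$ must lie on $\pa B_r(x)$.

\subsection{The approximate flows}
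We consider the problem
\begin{equation}\label{approx}
\pa_tu+u\cdot\na u+\na p_\eps[u]=0,\qquad u(0)=u_0 .
\end{equation}

\begin{lemma}\label{lem:local}
Problem \eqref{approx} has a maximal solution $u\in C([0,T_\eps);Y)$. If $T_\eps<\infty$, then $\|u(t)\|_Y$ is unbounded.
\end{lemma}

\begin{proof}
Fix $\eps$. Since $|\na\beta|\le\eps^{-1}|\na p|\chi_{\{p<0\}}$, Lemma \ref{lem:pen} and the Calder\'on--Zygmund inequality show that $u\mapsto\na p_\eps[u]$ maps bounded sets of $Y$ into bounded sets of $Y$. On such sets it is Lipschitz for the $H^1$ norm, by Lemma \ref{lem:pen}(c) and the bound $\|\beta-\tilde\beta\|_2\le C_\eps\|p-\tilde p\|_{2^*}$. Consider the iteration
\[
\pa_tu^{j+1}+u^j\cdot\na u^{j+1}=-\na p_\eps[u^j],\qquad u^{j+1}(0)=u_0 .
\]
By the standard estimates for linear transport equations, it is bounded in $C_tY$ and contracts in $C_tH^1$, on a time interval depending only on $\eps$ and $\|u_0\|_Y$. For the contraction one uses $\|\varphi\,D^2u^j\|_2\le\|\varphi\|_{2^*}\|D^2u^j\|_n$. The limit solves a transport equation with source in $L^\infty_tY$, and so is continuous with values in $Y$.
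\end{proof}

In the next two subsections we fix $M$, and we consider solutions of \eqref{approx} on time intervals $[0,T']\subset[0,1]$ on which $\|u(t)\|_Y\le M$. The constants depend only on $M$ and on the data. The phrase ``for $t$ and $\eps$ small'' refers to thresholds with the same dependence. We write $p=p_\eps[u]$, $\lambda=\lambda[u]$ and
\[
q=D_tp,\qquad V=\eps^{-1}\chi_{\{p<0\}},\qquad \L=-\Delta+V .
\]
From \eqref{approx} and Lemma \ref{lem:pen}(b) we get
\begin{equation}\label{dt}
\|\pa_tu\|_{H^1}+\|\pa_tu\|_{W^{1,s}}\le C .
\end{equation}
Hence $\lambda$ is Lipschitz in time with values in $L^1\cap L^s$. By Lemma \ref{lem:pen}(c), $p-\bar p$ is then Lipschitz in time with values in $\dot H^1\cap L^\infty$, uniformly in $\eps$. The chain rule gives, almost everywhere,
\begin{equation}\label{chain}
\beta=-Vp,\qquad \na\beta=-V\na p,\qquad D_t\beta=-Vq .
\end{equation}

\subsection{Maximum principle for $D_tp$}

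\begin{lemma}\label{lem:q}
For a.e. $t$ we have
\begin{equation}\label{L}
\L p=\lambda,\qquad \L\na p=\na\lambda,\qquad \L q=S[u,p],
\end{equation}
and $\|q\|_\infty+\int|\na q|^2+Vq^2\le C$. As $(t,\eps)\to0$, we have $p(t)\to p_0$ and $\lambda(t)\to\lambda[u_0]$ uniformly, and $q(t)\to q_0$ locally uniformly in $\RR^n\setminus Z$.
\end{lemma}

\begin{proof}
The first two equations follow from \eqref{pen} and \eqref{chain}, and in the same way $\L\pa_tp=\pa_t\lambda$. Therefore
\[
\L q=D_t\lambda-2\na u:D^2p-\Delta u\cdot\na p .
\]
Since $D_t\na u=-(\na u)^2-D^2p$, we have $D_t\lambda=-2\tr((\na u)^3)-2\na u:D^2p$. This is the third equation. The source $S[u,p]$ is bounded in $L^1\cap L^s$ and $q\in\dot H^1$, so the bounds on $q$ follow from \eqref{green} and the energy identity.

Take any sequence $(t_j,\eps_j)\to0$ and corresponding solutions. By \eqref{dt}, Lemma \ref{lem:pen} and interpolation, $u_j\to u_0$ and $p_j\to p_0$ in $C^1$, uniformly on $\RR^n$. Their second derivatives converge weakly, so that $S[u_j,p_j]\to S[u_0,p_0]$ in $\mathcal D'$. Let $q_\infty$ be a weak limit point of $q_j$ in $\dot H^1$.

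On a compact subset of $\RR^n\setminus Z$ we have $V_j=0$ for large $j$. Hence $q_j$ is locally bounded in $W^{2,s}$ outside $Z$. Along the subsequence it converges locally uniformly there, and $-\Delta q_\infty=S[u_0,p_0]$ in $\RR^n\setminus Z$. On a compact subset of the interior of $Z$ we have $p_j<0$ for large $j$, by Assumption \ref{ass:grow}(i) and \eqref{growth}. The integral of $q_j^2$ over such a set is thus at most $C\eps_j$, and $q_\infty\in\mathcal H$. By Assumption \ref{ass:grow}(ii), $q_\infty=q_0$.
\end{proof}

We can now construct the barrier. The term $\Delta u\cdot\na p$ in \eqref{S} is not bounded, and we absorb it by means of the weight $\psi$ below.

\begin{lemma}\label{lem:barrier}
There are a bounded open set $N\supset Z$ and $c_1>0$ such that the following holds for $\eps$ small and a.e. small $t$. We have $p\ge c_1$ outside $N$, and there is a function $z\ge0$ on $\overline N$ with
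\begin{equation}\label{z}
\L z\ge1\ \text{ in }N,\qquad z\ge c_1\ \text{ on }\pa N,\qquad Vz\le C+D_t\beta\ \text{ in }N .
\end{equation}
Moreover $q\le C\eps$ in $N$.
\end{lemma}

\begin{proof}
By Assumption \ref{ass:grow}(i) and Lemma \ref{lem:q}, there are $c>0$ and a neighborhood $N_0$ of $Z$ such that $\lambda\le-c$ in $N_0$ for $t$ and $\eps$ small. Let $C_0$ be a bound for $\|\lambda\|_\infty$, and set $\hat p=p+C_0\eps$. By Lemma \ref{lem:pen}, $\hat p$ is nonnegative on $\RR^n$ and has bounded second derivatives. Hence $|\na p|^2\le C_1\hat p$, and
\[
S[u,p]\le C+C_1|\Delta u|^2\,\hat p .
\]
Define $\psi=C_1G*|\Delta u|^2\ge0$. Since $|\Delta u|^2$ is bounded in $L^1\cap L^{s/2}$ and $s/2>n$, both $\psi$ and $\na\psi$ are bounded. As $\L\hat p=\lambda+C_0\eps V\ge\lambda$, we get
\[
\L(\psi\hat p)=\psi\,\L\hat p-2\na\psi\cdot\na p+C_1|\Delta u|^2\hat p\ \ge\ -C+C_1|\Delta u|^2\hat p .
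\]
The function
\[
z=\psi\hat p-Kp-q
\]
therefore satisfies $\L z\ge Kc-C$ in $N_0$. We fix $K$ so large that $Kc-C\ge1$ and $K\ge\|\psi\|_\infty$.

By Assumption \ref{ass:grow}(iii), we can choose $r>0$ such that $N=\{\mathrm{dist}(\cdot,Z)<r\}$ lies in $N_0$ and $q_0\le-(K+1)p_0$ on $\pa N$. Let $2c_1=\inf_{\RR^n\setminus N}p_0>0$. For $t$ and $\eps$ small, Lemma \ref{lem:q} gives $p\ge c_1$ outside $N$, and $z\ge-q-Kp\ge c_1$ on $\pa N$. By the weak maximum principle, $z\ge0$ in $N$. This means that
\[
q\le(\psi-K)\hat p+KC_0\eps\le KC_0\eps\qquad\text{in }N .
\]
Finally, \eqref{chain} gives $Vz=\psi V\hat p+K\beta+D_t\beta$, where $V\hat p\le C_0$ and $\beta\le C_0$.
\end{proof}

\subsection{Bounds on the second derivatives of $u$}
At a fixed time, $\na\beta$ is not bounded in $L^s$ uniformly in $\eps$. The next lemma shows that its integral along trajectories is bounded, and even small. This is the central estimate of the proof.

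\begin{lemma}\label{lem:key}
For $t$ and $\eps$ small, the function
\[
I(a)=\int_0^t|\na\beta|(X_\sigma(a),\sigma)\,d\sigma
\]
satisfies $\|I\|_2+\|I\|_s\le Ct^{1/s}$.
\end{lemma}

\begin{proof}
At a fixed time, let $F=|\na\lambda|$, which is bounded in $L^1\cap L^s$. Set
\[
F_1=\chi_N+F\chi_{\RR^n\setminus N},\qquad F_2=F^s\chi_N+F\chi_{\RR^n\setminus N},\qquad h=G_VF_1,\qquad k=G_VF_2 .
\]
Then $F=F_1^{1-1/s}F_2^{1/s}$. By \eqref{L} and H\"older's inequality for the positive kernel $G_V$,
\begin{equation}\label{holder}
|\na p|\le G_VF\le h^{1-1/s}\,k^{1/s}.
\end{equation}
By \eqref{green} we have $h\le G*F_1\le C$ and $\int Vk\le\int F_2\le C$. Since $\L h=1$ in $N$, the maximum principle and \eqref{z} give $h\le Cz$ in $N$. Outside $N$, both $V$ and $D_t\beta$ vanish. Thus $Vh\le C(C+D_t\beta)$ almost everywhere, and for a.e. $a$
\[
\int_0^t(Vh)(X_\sigma(a),\sigma)\,d\sigma\le C\big(Ct+\|\beta\|_\infty\big)\le C .
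\]
Using $|\na\beta|=V|\na p|$, \eqref{holder} and H\"older's inequality in time, we deduce
\[
I(a)^s\le C\int_0^t(Vk)(X_\sigma(a),\sigma)\,d\sigma .
\]
We integrate in $a$. The Jacobian of the flow is bounded from below, so $\int I^s\le Ct$. The $L^2$ bound follows because $I$ vanishes outside a fixed ball.
\end{proof}

\begin{lemma}\label{lem:close}
There is $C_*\ge1$, depending only on $n$ and $s$, such that for $t$ and $\eps$ small
\[
\|u(t)\|_Y\le C_*\|u_0\|_Y+Ct^{1/s}.
\]
\end{lemma}

\begin{proof}
Let $g=\div u$ and $\omega=\na u-\na u^T$. From $D_t\na u=-(\na u)^2-D^2p$ and \eqref{pen} we obtain
\[
D_tg=\beta,\qquad D_t\omega=((\na u)^2)^T-(\na u)^2 .
\]
We integrate these equations along the flow and differentiate with respect to the label $a$. For $t$ small, $X_t$ and its inverse are $2$-Lipschitz. Hence, for $r=2$ and $r=s$,
\[
\|\na g(t)\|_r+\|\na\omega(t)\|_r\le C(n,s)\big(\|D^2u_0\|_r+\|I\|_r\big)+Ct .
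\]
Since $\Delta u_i=\pa_ig+\sum_j\pa_j\omega_{ij}$, the Calder\'on--Zygmund inequality bounds $\|D^2u\|_r$ by $C(n,s)$ times the left hand side. We conclude with Lemma \ref{lem:key}, and with \eqref{dt} for the lower order derivatives.
\end{proof}

\subsection{Passing to the limit}
Take $M=C_*\|u_0\|_Y+2$. Choose $T>0$ and $\eps_0>0$ below the thresholds of the previous lemmas, with $CT^{1/s}\le1$. For $\eps\le\eps_0$ and $t\le T$, Lemma \ref{lem:close} improves the bound $\|u\|_Y\le M$ to $\|u\|_Y\le M-1$. By Lemma \ref{lem:local} and continuity, the solution $u_\eps$ of \eqref{approx} exists on $[0,T]$ and is bounded by $M$ in $Y$.

Along a subsequence, $u_\eps$, $p_\eps$ and their spatial gradients converge locally uniformly on $\RR^n\times[0,T]$. The limit $(u,p)$ satisfies (a). For every $t$ it satisfies \eqref{char} with $\lambda=\lambda[u(t)]$, and $p\ge c_1$ outside $N$. This gives (b). By Lemma \ref{lem:barrier}, $D_tp\le0$ a.e. in $N$. Outside $N$ we have $D_tp\le C\le Cp/c_1$. So $D_tp\le Cp$, and $e^{-Ct}p(X_t(a),t)$ is nonincreasing in $t$ for every $a$.

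We define the density by
\begin{equation}\label{rho}
\rho(X_t(a),t)=\rho_0(a)\exp\Big(-\int_0^t\div u(X_\sigma(a),\sigma)\,d\sigma\Big),
\end{equation}
so that the continuity equation holds. The limit satisfies \eqref{div}. Hence $\div u\ge0$ and $\rho\le1$. If $p(X_t(a),t)>0$, then $p$ was positive along this trajectory at all earlier times. By Assumption \ref{ass:data} and \eqref{div}, for a.e. such $a$ we have $\div u=0$ and $\rho=1$ along the trajectory up to time $t$. Thus $p\,\div u=0$ and $p(1-\rho)=0$, which completes (c). Since $\na p=0$ on $\{p=0\}$, we have $\rho D_tu=-\rho\na p=-\na p$, which is the momentum equation.

Finally, $1-\rho$ and $\div u$ are supported in $\overline N$, so that
\[
\frac d{dt}\int(1-\rho)=\int\div u,\qquad \frac d{dt}\int\frac12\rho|u|^2=-\int u\cdot\na p=\int(p-\bar p)\,\div u=-\bar p\int\div u .
\]
The energy is conserved, and Theorem \ref{thm:main} is proved. \qed

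\section{Proof of Theorems \ref{thm:pressure} and \ref{thm:unique}}

As in \cite{GKM}, we test the continuity equation with a competitor $Q\ge0$ for the obstacle problem. The quantity $\int(1-\varrho)Q$ is nonnegative, and it vanishes initially if $Q$ is supported in the saturated set. We combine this with the relative energy method \cite{Da}. A distance weighted by the pressure is also used for free surface flows in \cite{IPTT}.

\begin{lemma}\label{lem:rel}
Let $(\varrho,v,\pi)$ be a weak solution. Let $U$ be a $C^1$ vector field which belongs, with its first derivatives in $(x,t)$, to $L^\infty(0,T;L^2\cap L^\infty)$. Assume that $\div U$ is nonnegative and supported in a fixed ball. Let $Q\ge0$ be bounded and Lipschitz, with $Q-\bar p\in L^\infty(0,T;\dot H^1)$. Set $w=v-U$, $D_t=\pa_t+U\cdot\na$ and
\[
\mathcal R(t)=\int\frac12\varrho|w|^2+(1-\varrho)Q\,dx .
\]
Then for a.e. $t$, with $\mathcal R(0)$ computed from the data,
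\[
\mathcal R(t)\le\mathcal R(0)+\int_0^t\!\!\int|\na U|\,\varrho|w|^2-\varrho w\cdot(D_tU+\na Q)+Q\,\div U+(1-\varrho)D_tQ\,dx\,d\sigma .
\]
\end{lemma}

\begin{proof}
We test the momentum equation with $U$, and the continuity equation with $|U|^2/2$ and $Q-\bar p$. This is justified by a cutoff $\zeta(x/R)$. Indeed, the gradient of the cutoff tends to $0$ uniformly, is bounded in $L^n$ and is supported in $\{|x|\ge R\}$, and $\frac1{2^*}+\frac12+\frac1n=1$. We obtain
\begin{align*}
\frac d{dt}\int\frac12\varrho|U|^2-\varrho v\cdot U&=-\int\varrho w\cdot D_tU+\varrho\,w\otimes w:\na U+(\pi-\bar p)\,\div U,\\
\frac d{dt}\int(1-\varrho)(Q-\bar p)&=\int(1-\varrho)D_tQ-\varrho w\cdot\na Q+(Q-\bar p)\,\div U .
\end{align*}
We integrate in time, add \eqref{energy}, and discard the term $-\pi\,\div U\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We take $(U,Q)=(u,p)$. Then $\mathcal R(0)=0$, and (a)--(c) give $\mathcal R(t)\le C\int_0^t\mathcal R$. Hence $\varrho(v-u)=0$. Now $\varrho$ and $\rho$ solve the same continuity equation with a Lipschitz velocity, and so they coincide. The momentum equations give $\na\pi=\na p$. Since $\pi-p\in L^1(0,T;L^1+L^{2^*})$, we get $\pi=p$.
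\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
We have $A\in H^1\cap L^\infty$, and $\div A=-\lambda[u_0]\chi_Z\ge0$ by Lemma \ref{lem:pen}. Let $A_\eta$ be a mollification of $A$ at scale $\eta$. We apply Lemma \ref{lem:rel} to
\[
U=u_0+tA_\eta,\qquad Q=p_0\circ X_t^{-1},
\]
where $X_t$ is the flow of $U$. Then $D_tQ=0$ and $\mathcal R(0)=0$. For fixed $\eta$,
\[
\|D_tU+\na Q\|_2\to\|A_\eta-A\|_2\qquad\text{as }t\to0 .
\]
The function $\div U$ is supported within distance $\eta$ of $Z$, and $p_0\le C\,\mathrm{dist}(\cdot,Z)^2$. So $\int Q\,\div U\le Ct(\eta+t)^2$. The essential supremum $m(t)$ of $\mathcal R$ on $(0,t)$ therefore satisfies
\[
m\le C_\eta\,t\,m+t\sqrt{2m}\,\big(\|A_\eta-A\|_2+o(1)\big)+Ct^2(\eta+t)^2 .
\]
Hence $\limsup_{t\to0}m/t^2\le C(\|A_\eta-A\|_2^2+\eta^2)$. Letting $\eta\to0$, we obtain the expansion of $v$.

Now let $\varphi\in C_c^\infty(\RR^n)$ and $\xi=\na G*\varphi$, so that $\div\xi=-\varphi$. We test the momentum equation with $\xi$ and the continuity equation with $u_0\cdot\xi$. For a.e. $\delta$,
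\[
\int\varrho(v-u_0)(\delta)\cdot\xi=\int_0^\delta\!\!\int\varrho(v-u_0)\cdot(v\cdot\na\xi)-\varrho\,(v\cdot\na u_0)\cdot\xi-(\pi-\bar p)\varphi .
\]
We divide by $\delta$ and use the expansion of $v$, together with the fact that $\varrho(t)\to1$ weakly-$*$ as $t\to0$. This gives
\[
\frac1\delta\int_0^\delta\!\!\int(\pi-\bar p)\varphi\ \longrightarrow\ -\int(A+u_0\cdot\na u_0)\cdot\xi=\int\na p_0\cdot\xi=\int(p_0-\bar p)\varphi .
\]
The left hand side is continuous in $\delta>0$, so no exceptional set is needed.
\end{proof}

\section{Proof of Corollary \ref{cor:onset} and Theorem \ref{thm:shape}}

\begin{proof}[Proof of Corollary \ref{cor:onset}]
For $t\le0$ we have $P=P[u]=p[u]$. The computation of Lemma \ref{lem:q}, with $V=0$, gives $D_tP=G*S[u,P]$, which is bounded and continuous. On $Z\times\{0\}$ we have $\na P=0$. Hence $q_0=\pa_tP<0$ and $\lambda=-\Delta P<0$ there, and Theorem \ref{thm:main} applies to the data $(1,u(0))$.

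We glue the two solutions at $t=0$. For $t\le0$ we have $D_tP<0$ near $Z\times\{0\}$, and $P$ is bounded away from zero elsewhere. So $D_tP\le CP$, the glued solution has properties (a)--(c), and Theorem \ref{thm:unique} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
\emph{The ellipsoid.} We recall a classical construction (see \cite{DF}). Choose coordinates in which $H$ is diagonal, with entries $H_i$. The potential of the ellipsoid with semi-axes $\ell_i$ along these coordinates is
\[
G*\chi_\E(y)=\frac{\ell_1\cdots\ell_n}4\int_0^\infty\Big(1-\sum_i\frac{y_i^2}{\ell_i^2+\sigma}\Big)_+\prod_i(\ell_i^2+\sigma)^{-1/2}\,d\sigma .
\]
It equals a quadratic polynomial in $\E$, and it is strictly larger than this polynomial outside $\E$. To match the coefficients with $H$, we minimize $\int_0^\infty\prod_i(\ell_i^2+\sigma)^{-1/2}d\sigma$ under the constraint $\sum H_i\ell_i^2=1$. The minimizer is interior, because the derivative with respect to $\ell_i^2$ is $-\infty$ at $\ell_i=0$. The Lagrange condition says that the Hessian of the polynomial is proportional to $H$, and its trace is $-1$. A dilation then adjusts the constant term and gives \eqref{ellipsoid}.

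Thus $\gamma=(\tr H)\chi_\E$ solves the problem
\begin{equation}\label{limit}
W:=\tfrac12\,y\cdot Hy-b+G*\gamma\ge0,\qquad \gamma\ge0,\qquad \gamma W=0,
\end{equation}
and $\{W=0\}=\E$. This problem has only one bounded, compactly supported solution $\gamma$, since two solutions satisfy
\[
\int|\na G*(\gamma-\gamma')|^2=\int(\gamma-\gamma')(W-W')\le0 .
\]

\emph{Blow-up of the pressure.} For $t\ge0$ let $\tilde P(t)=P[u(t)]$. As in Lemma \ref{lem:q},
\[
-\Delta D_t\tilde P=-2\tr((\na u)^3)-2\na u:(D^2p+D^2\tilde P)-\Delta u\cdot\na\tilde P .
\]
The right hand side is bounded in $L^1\cap L^s$, and it converges in $\mathcal D'$ to $S[u_0,p_0]$ as $t\to0$. Hence $D_t\tilde P$ is bounded and converges locally uniformly to $q_0$, with $q_0(0)=-b$. Integrating along the flow, and using $X_t(a)=a+O(t)$, we get
\[
t^{-1}\tilde P(\sqrt t\,y,t)\to\tfrac12\,y\cdot Hy-b\qquad\text{locally uniformly in }y .
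\]
Moreover $|\tilde P(t)-p_0|\le Ct$ and $p_0\ge c\min(|x|^2,1)$. So $\{p(t)=0\}\subset\{\tilde P(t)\le0\}\subset B_{C\sqrt t}$.

By Lemma \ref{lem:pen}, $p=\tilde P+G*\beta$ with $\beta=-\lambda\chi_{\{p=0\}}$. The functions $\gamma_t(y)=\beta(\sqrt t\,y,t)$ are bounded and supported in $B_C$, and
\[
W_t(y):=t^{-1}p(\sqrt t\,y,t)=t^{-1}\tilde P(\sqrt t\,y,t)+G*\gamma_t(y).
\]
Every weak-$*$ limit of $\gamma_t$ solves \eqref{limit}. Therefore $W_t\to W$ locally uniformly. Since $W>0$ outside $\E$, we get $\{W_t=0\}\subset(1+\eta)\E$ for small $t$. Since $W=0$ in $\E$, the rescaled form of \eqref{growth} gives $W_t=0$ in $(1-\eta)\E$ for small $t$.

\emph{The void.} By \eqref{div} and \eqref{rho} we have $\div u=O(t)$ and $1-\rho=O(t^2)$, and both functions are supported in the cavity. There $-\lambda=\tr H+o(1)$. Consequently
\[
\frac{d^2}{dt^2}\int(1-\rho)=\frac d{dt}\int\div u=\int\beta+(\div u)^2=(\tr H+o(1))\,|\E|\,t^{n/2}.
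\]
Two integrations complete the proof.
\end{proof}

\appendix
\section{Flows which cavitate}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $\mathcal S$ be the space of odd, divergence free Schwartz fields, and write $\Pi[u]=G*\lambda[u]$. For $u\in\mathcal S$ this function is even. The field
\[
u^*=e^{-|x|^2/2}(-x_2,x_1,0,\dots,0)\in\mathcal S
\]
satisfies $\lambda[u^*]=\frac12(\pa_1^2+\pa_2^2)e^{-|x|^2}$. The Fourier transform of $\Pi[u^*]$ is thus negative a.e. It follows that $\Pi[u^*]$ has a unique global minimum, at $0$, and that this minimum is negative and nondegenerate. The same is true for every $u\in\mathcal S$ close to $u^*$ in $Y$.

For the solution of \eqref{euler} passing through such a field $u$, the value of $\pa_tP$ at the minimum is the cubic form
\[
\Gamma(u)=\big(G*S[u,\Pi[u]]\big)(0).
\]
We claim that $\Gamma$ does not vanish identically on $\mathcal S$. Restricting it to a line, we then find $u$ close to $u^*$ with $\Gamma(u)\ne0$. Since $\Pi[-u]=\Pi[u]$ and $\Gamma(-u)=-\Gamma(u)$, one of the fields $u_0=\pm u$ has $\Gamma(u_0)<0$. With $\bar p=-\Pi[u_0](0)$, condition \eqref{nondeg} holds, and $P>0$ for small negative times. The persistence statement follows from the continuity of $\Pi[u]$ in $C^2$, and of $G*S[u,\Pi[u]]$ in $C^0$, with respect to $u\in Y$.

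To prove the claim, let $v,w\in\mathcal S$ have disjoint compact supports which do not contain $0$, and set $R=\Pi[w]$. Then $R$ is harmonic near the support of $v$, and $\Pi[w+\eta v]=R+\eta^2\Pi[v]$. The coefficient of $\eta$ in $\Gamma(w+\eta v)$ is
\[
\int G\,\big(-4\na v:D^2R-\Delta v\cdot\na R\big)=\int G\,\big(-2\na v:D^2R-\Delta(v\cdot\na R)\big)=2\int v\cdot D^2R\,\na G .
\]
If $\Gamma\equiv0$, the odd field $D^2R\,\na G$ is therefore curl free in a punctured neighborhood of $0$. This means that $D^2R(x)$ commutes with $D^2G(x)$, and hence with $x\otimes x$. Letting $x\to0$ along rays, we see that $D^2R(0)$ is a multiple of the identity. Being trace free, it vanishes.

On the other hand, let $w_1\ne0$ be smooth, compactly supported and divergence free, with values in the $(x_1,x_2)$ plane. The matrix $\int w_1\otimes w_1$ is not a multiple of the identity. So the leading term $D^2G:\int w_1\otimes w_1$ of $\Pi[w_1]$ at infinity is not zero, and $D^2\Pi[w_1](-y)\neq0$ for some arbitrarily large $y$. For $w(x)=w_1(x-y)-w_1(-x-y)$ we obtain $D^2R(0)=2D^2\Pi[w_1](-y)\ne0$, a contradiction.
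\end{proof}

\begin{thebibliography}{99}
\bibitem{Be1} F. Berthelin, Existence and weak stability for a pressureless model with unilateral constraint, \emph{Math. Models Methods Appl. Sci.} 12 (2002).
\bibitem{Be2} F. Berthelin, Theoretical study of a multidimensional pressureless model with unilateral constraint, \emph{SIAM J. Math. Anal.} 49 (2017).
\bibitem{BP} R. Bianchini and C. Perrin, Soft congestion approximation to the one-dimensional constrained Euler equations, \emph{Nonlinearity} 34 (2021).
\bibitem{BBCR} F. Bouchut, Y. Brenier, J. Cortes and J.-F. Ripoll, A hierarchy of models for two-phase flows, \emph{J. Nonlinear Sci.} 10 (2000).
\bibitem{Bo} G. Bouligand, Un th\'eor\`eme relatif \`a la pression au sein d'un liquide parfait en mouvement irrotationnel, \emph{J. Math. Pures Appl.} (9) 6 (1927), 427--433.
\bibitem{BK} H. Brezis and D. Kinderlehrer, The smoothness of solutions to nonlinear variational inequalities, \emph{Indiana Univ. Math. J.} 23 (1974).
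\bibitem{Ca} L. A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} 4 (1998).
\bibitem{CJK} C. Collins, M. Jacobs and I. Kim, Free boundary regularity for tumor growth with nutrients and diffusion, preprint (2023).
\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979).
\bibitem{DHN} P. Degond, J. Hua and L. Navoret, Numerical simulations of the Euler system with congestion constraint, \emph{J. Comput. Phys.} 230 (2011).
\bibitem{DF} E. DiBenedetto and A. Friedman, Bubble growth in porous media, \emph{Indiana Univ. Math. J.} 35 (1986).
\bibitem{GKM} N. Guillen, I. Kim and A. Mellet, A Hele-Shaw limit without monotonicity, \emph{Arch. Ration. Mech. Anal.} 243 (2022); arXiv:2012.02365.
\bibitem{Ha} J. Hadamard, \emph{Le\c{c}ons sur la propagation des ondes et les \'equations de l'hydrodynamique}, Hermann, Paris, 1903.
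\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations, arXiv:2309.05625.
\bibitem{KP} T. Kato and G. Ponce, Commutator estimates and the Euler and Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 41 (1988).
\bibitem{LM} P.-L. Lions and N. Masmoudi, On a free boundary barotropic model, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999).
\bibitem{MP} B. Maury and A. Preux, Pressureless Euler equations with maximal density constraint: a time-splitting scheme, in \emph{Topological Optimization and Optimal Transport}, De Gruyter, 2017.
\bibitem{Mo1} J.-J. Moreau, Sur la naissance de la cavitation dans une conduite, \emph{C. R. Acad. Sci. Paris} 259 (1964).
\bibitem{Mo2} J.-J. Moreau, Principes extr\'emaux pour le probl\`eme de la naissance de la cavitation, \emph{J. M\'ecanique} 5 (1966).
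\bibitem{Pe} C. Perrin, Microscopic derivation of the one-dimensional constrained Euler equations, arXiv:2604.02844.
\end{thebibliography}

\end{document}
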